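# The Ernst–Brito conjecture for moderately hard potentials, in every dimension and for every restitution coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the freely cooling, spatially homogeneous inelastic Boltzmann equation with collision rate $|v-v_*|^\gamma$. In every dimension $d\ge2$ we find $\gamma_0>0$ such that, for $0<\gamma\le\gamma_0$ and every restitution coefficient in $[0,1)$, the homogeneous cooling state is unique and attracts all non-trivial finite-energy solutions. Convergence holds in weighted total variation, at an algebraic rate. We prove the analogous result for $L^1$ data in dimension one, which answers a question of Alonso, Bagland, Cañizo, Lods and Throm. For weakly inelastic hard spheres, we remove the dependence of the Mischler–Mouhot threshold on the initial datum.

## 1. Introduction

### 1.1 The problem

Fix $d\ge1$, an exponent $\gamma\in[0,1]$ and a restitution coefficient $\alpha\in[0,1)$. Put $\beta=(1+\alpha)/2$. A collision of $v,v_*\in\mathbb R^d$ with impact direction $n\in S^{d-1}$ produces
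$$v'=v_*+u^+,\quad v_*'=v_*+u^-,\qquad\text{where } u=v-v_*,\quad u^-=\beta(u\cdot n)n,\quad u^+=u-u^- .$$

Let $dn$ be the uniform probability on the sphere. The angular kernel is a measurable function $a:[0,1]\to[0,A]$ with $\int a(|n_1|)\,dn=1$. Write $\mathbb E_u$ for integration against $a(|u\cdot n|/|u|)\,dn$, using any fixed direction if $u=0$. For signed measures $f,g$ define
$$\int\varphi\,dQ_\gamma^+(f,g)=\frac12\iint|u|^\gamma\,\mathbb E_u[\varphi(v')+\varphi(v_*')]\,f(dv)g(dv_*),$$
$$Q_\gamma(f,g)=Q_\gamma^+(f,g)-\tfrac12(\nu_fg+\nu_gf),\qquad \nu_f(v)=\int|v-v_*|^\gamma f(dv_*).$$
The inelastic Boltzmann equation is
$$\partial_tf=Q_\gamma(f,f).\tag{1}$$
Maxwell molecules are the case $\gamma=0$. Hard spheres are the case $\gamma=1$, $a(z)\propto z$. All the kernels $|u\cdot n|^\gamma$ are covered, after normalisation, with $A$ depending only on $d$.

Put $\langle v\rangle=1+|v|$ and $m_q(f)=\int|v|^q\,df$. Let $\mathcal M_q$ be the space of signed measures with norm $\|h\|_q=\int\langle v\rangle^q\,d|h|$.

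A *solution* is a weakly continuous family $(f_t)_{t\ge0}$ of centred probability measures that satisfies (1) in integrated form, with $m_2(f_t)$ bounded and $m_{2+\gamma}(f_t)$ integrable on bounded intervals. The last condition says that the energy dissipation rate is integrable.

For $f\ne\delta_0$, let $f^\natural$ be the image of $f$ under $v\mapsto v/\sqrt{m_2(f)}$. A *profile* is a measure $G$ such that some solution has $f_t^\natural=G$ for all $t$. Such a solution is called a homogeneous cooling state.

The **Ernst–Brito conjecture** [1] asserts that the profile is unique and that $f_t^\natural$ converges to it for every non-trivial solution. See also Conjectures 1 and 2 in [8, §5].

### 1.2 Previous results

* **Maxwell molecules.** The conjecture was proved by Bobylev, Cercignani and Toscani [2]. Rates, general finite-energy data and strong convergence are treated in [3–6].
* **Nearly elastic hard spheres.** Profiles exist [8]. Mischler and Mouhot [9] proved uniqueness for $\alpha$ close to $1$. They proved convergence for data in $L^1\cap\mathcal M_3$, under a smallness condition on $1-\alpha$ that depends on the datum.
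* **Dimension one.** Profiles exist [10]. Alonso, Bagland, Cañizo, Lods and Throm [11] proved uniqueness of the $L^1$ profile for $\alpha=0$ and small $\gamma>0$. This was the first uniqueness result with $\gamma>0$ and strong inelasticity. They left open whether this profile attracts all $L^1$ solutions.

To my knowledge, for $\gamma>0$ and $\alpha$ away from $1$, uniqueness was not known in any dimension $d\ge2$, and convergence was not known in any dimension.

### 1.3 New results

**Theorem A.** *Let $d\ge2$. There are $\gamma_0,\mu>0$, depending only on $d$ and $A$, such that the following holds for every $\alpha\in[0,1)$ and every $\gamma\in(0,\gamma_0]$.*

1. *There is exactly one profile $G$. It has a radial density and finite moments of all orders.*
2. *Every centred probability measure $f_0\neq\delta_0$ of finite energy is the initial value of a solution. Every such solution satisfies, as $t\to\infty$,*
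$$\|f_t^\natural-G\|_{5/2}=O(t^{-b}),\qquad b=\frac{\mu}{\gamma(1-\alpha^2)}\ge2 .$$
3. *(Sharp Haff law.) There is $\zeta>0$, independent of the solution, such that $m_2(f_t)^{-\gamma/2}=\zeta\,(t+t_0)+O(t^{1-b})$ for some $t_0\in\mathbb R$.*

*For $d=1$ the same statements hold for absolutely continuous data and profiles, with $\gamma_0$ and $\mu$ depending on $\alpha$.*

Some restriction is necessary when $d=1$, since atomic data then stay atomic and cannot converge in total variation.

**Theorem B.** *For hard spheres in $\mathbb R^3$ there is an absolute constant $\alpha_0<1$ with the following property. For $\alpha\in(\alpha_0,1)$, every solution with absolutely continuous finite-energy datum satisfies $\|f_t^\natural-G\|_2\to0$, where $G$ is the profile of [9].*

The proof of Theorem A is self-contained. Theorem B combines one of our moment bounds with [9]. Strongly inelastic hard spheres are not covered.

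### 1.4 Method and credit

The guiding idea comes from Raoul's work on the infinitesimal model of population genetics [12]. There, a constant-rate binary interaction contracts a weak distance once its neutral moment is factored out, and a solution-dependent time change normalises the rate. A nearly constant multiplicative factor in the rate is not a Lipschitz perturbation for that distance. It becomes one on distributions satisfying a density bound and a tail bound, and the dynamics supplies both bounds.

Here the factor is $|v-v_*|^\gamma$ and the neutral moment is the energy. The factor vanishes on the diagonal and is unbounded at infinity. We therefore replace Raoul's lower bound on the density by an approximate smoothness bound (Section 4). We then use that bound to couple the weak distance with weighted total variation (Section 5).

The weak distance is the Fourier metric of [13], with a second-moment correction as in [3]. Coupling a weak and a strong norm is the Doeblin–Fortet method; related splittings are used in [11, 14]. Splitting Wild sums into a smooth part and a small part goes back to [15].

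## 2. Moments and the normalised equation

A constant is *structural* if it depends only on $d$ and $A$ when $d\ge2$, and only on $\alpha$ when $d=1$. Unless stated otherwise, $C$ and $c$ are positive structural constants, and $\varepsilon(\gamma)$ is a structural function tending to $0$ as $\gamma\to0$. These may change from line to line. "Small $\gamma$" means below a structural threshold, at most $1/8$. The meaning of "large $\tau$" may depend on the solution. We fix
$$s=\tfrac94,\qquad k=\tfrac52,\qquad K=\tfrac{11}4 .$$

### 2.1 The gap

Let $z=|u\cdot n|/|u|$. Its law under $\mathbb E_u$ does not depend on $u$. We have $|u^\pm|=r_\pm|u|$, where
$$r_-=\beta z,\qquad r_+=(1-\beta(2-\beta)z^2)^{1/2}.$$
Set
$$\kappa=\beta(1-\beta)\,\mathbb Ez^2,\qquad \Lambda(q)=\mathbb E[r_+^q+r_-^q],\qquad \Delta(q)=1-\Lambda(q)-q\kappa .$$
Then $0<4\kappa\le1-\alpha^2$ and $\Lambda(2)=1-2\kappa$. Averaging over the orthogonal maps that fix $u$ gives
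$$\mathbb E_u[v'\otimes v'+v_*'\otimes v_*'-v\otimes v-v_*\otimes v_*]=-2\kappa\,u\otimes u-\lambda\Big(u\otimes u-\frac{|u|^2}dI\Big),\tag{2}$$
where $\lambda=\frac{2d\beta^2}{d-1}\mathbb E[z^2(1-z^2)]$ for $d\ge2$. For $d=1$ the last bracket vanishes, and we put $\lambda=1$.

**Lemma 1.** *There is a structural $\mu>0$ such that $\lambda\ge2\mu$ and $\Delta(q)\ge\mu$ for $q\in\{s,k,K\}$. If $d\ge2$, then also $\Delta(3)\ge\mu$.*

*Proof.* The function $\Delta$ is concave and $\Delta(2)=0$. If $d=1$, it is strictly concave and $\Delta(3)=1-\beta^3-(1-\beta)^3-3\beta(1-\beta)=0$, which suffices.

Let $d\ge2$. The function
$$x\mapsto1-(1-\beta(2-\beta)x)^{3/2}-\big(3\beta(1-\beta)+\beta^3\big)x$$
is concave on $[0,1]$ and vanishes at both ends, so it is nonnegative. Taking $x=z^2$ gives $\Delta(3)\ge\beta^3\,\mathbb E[z^2(1-z)]$. This expectation is at least $c$, because $a\le A$. Finally, $\Delta(q)\ge(q-2)\Delta(3)$ on $[2,3]$, and $\lambda\ge\frac12\mathbb E[z^2(1-z)]$. ∎

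### 2.2 A Povzner inequality and the Cauchy problem

**Lemma 2.** *Let $\gamma\in[0,1]$, $q>2$, $1\le R\le\infty$ and $\varphi(v)=\min(|v|^q,R^{q-2}|v|^2)$. Put $\theta=\Lambda(2)$ if $R<\infty$, and $\theta=\Lambda(q)$ if $R=\infty$. If $f$ is a probability measure with $\int|v|^\gamma\varphi\,df<\infty$, then*
$$\int\varphi\,dQ_\gamma(f,f)\le-2^{-\gamma}(1-\theta)\int|v|^\gamma\varphi\,df+C_q\,m_1(f)\int|v|^{\gamma-1}\varphi\,df .$$

*Proof.* We always have
$$|v'|\le r_+|v|+2|v_*|,\qquad|v_*'|\le r_-|v|+2|v_*|.\tag{3}$$
As a function of $x=|v|$, $\varphi$ satisfies $\varphi'(x)\le q\varphi(x)/x$ and $\varphi(3x)\le3^q\varphi(x)$, and $\varphi(x)/x^2$ is nondecreasing. Hence, for $|v_*|\le|v|$,
$$\mathbb E_u[\varphi(v')+\varphi(v_*')]\le\theta\varphi(v)+C_q|v_*|\,\varphi(v)/|v| .$$
By symmetry, the left side in the lemma is at most
$$-(1-\theta)\int\nu_f\varphi\,df+C_qm_1(f)\int|v|^{\gamma-1}\varphi\,df.$$
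Markov's inequality gives $\nu_f(v)\ge2^{-\gamma}|v|^\gamma(1-2m_1(f)/|v|)$, which concludes the proof. ∎

**Lemma 3.** *Let $\gamma\in(0,1]$. Every centred probability measure of finite energy is the initial value of a solution. Every solution belongs to $C^1((0,\infty);\mathcal M_q)$ for all $q$. If $f_0\ne\delta_0$, then $f_t\ne\delta_0$. If $f_0$ is absolutely continuous, so is $f_t$.*

*Proof.* Constants in this proof need not be structural.

*Existence.* Replace $|u|^\gamma$ by $\min(|u|^\gamma,j)$. The equation becomes an ODE in $\mathcal M_2$ with a global probability-valued solution $f^j$. By (2), its energy decreases and
$$\kappa\int_0^\infty\!\!\iint\min(|u|^\gamma,j)\,|u|^2\,df^j_t\,df^j_t\,dt\le m_2(f_0).$$
The $f^j$ are tight, and uniformly Lipschitz in time in $\mathcal M_0$. So a subsequence converges weakly, locally uniformly in time. For a bounded continuous test function, the collision integrand is continuous and $O(|u|^\gamma)$. The limit therefore solves (1). Fatou's lemma and Jensen's inequality show that its moment $m_{2+\gamma}$ is integrable in time.

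*Moments.* Let $f$ be any solution. Test functions of quadratic growth are admissible, by dominated convergence. Take $R<\infty$ in Lemma 2 and put $y=\int\varphi\,df_t$. Since $\theta<1$ and $\varphi\le|v|^q$,
$$y'\le-c\int|v|^\gamma\varphi\,df_t+C\le-c\,y^{1+\gamma/q}+C,$$
with constants independent of $R$. Hence $m_q(f_t)\le C(1+t^{-q/\gamma})$. Since $Q_\gamma$ is bounded from $\mathcal M_{q+\gamma}\times\mathcal M_{q+\gamma}$ to $\mathcal M_q$, the time regularity follows.

*The last two claims.* Duhamel's formula gives $f_t\ge f_0\exp(-\int_0^t\nu_{f_\sigma}d\sigma)$, so $f_t\neq\delta_0$ if $f_0\ne\delta_0$. If $u$ has an absolutely continuous law, so do $u^+$ and $u^-$. Thus $Q_\gamma^+(f,g)$ is absolutely continuous whenever $f$ or $g$ is. The mass of the singular part $f_t^{\rm s}$ therefore has derivative at most $\int(\nu_{f_t^{\rm s}}-\nu_{f_t})\,df_t^{\rm s}\le0$. ∎

### 2.3 Normalisation

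For a centred probability measure $g$ with $m_2(g)=1$, put $D(g)=\frac12\iint|u|^{2+\gamma}\,dg\,dg$. Then
$$1\le D(g)\le2^\gamma m_{2+\gamma}(g),\qquad D(g)\,m_q(g)\le2^\gamma m_{q+\gamma}(g)\quad(q\ge2).\tag{4}$$
The lower bound is Jensen's inequality. For the upper bound, the operator $X\mapsto X(v)-X(v_*)$ on vector fields has norm at most $\sqrt2$ from $L^2(g)$ to $L^2(g\otimes g)$, and at most $2$ on $L^\infty$. By Riesz–Thorin, its norm on $L^{2+\gamma}$ is at most $2^{1-1/(2+\gamma)}$. The last bound follows from Chebyshev's association inequality for the probability measure $|v|^2g$.

Let $\gamma>0$, let $f$ be a solution with $f_0\neq\delta_0$, and put $E(t)=m_2(f_t)$. Taking the trace in (2) gives
$$\frac d{dt}E^{-\gamma/2}=\gamma\kappa D(f_t^\natural)\ge\gamma\kappa .\tag{5}$$
So $\tau=\frac1{2\kappa}\log\frac{E(1)}{E(t)}$ is a $C^1$ change of time from $[1,\infty)$ onto $[0,\infty)$. The family $g_\tau=f_t^\natural$ solves
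$$\partial_\tau g+\kappa\operatorname{div}(vg)=\frac{Q_\gamma(g,g)}{D(g)} .\tag{6}$$
We call $g$ a *normalised solution*. When $d=1$ we also require it to be absolutely continuous. With this clock all solutions have the same drift, so comparing two of them costs no derivative.

Let $U_\tau$ be the push-forward by $v\mapsto e^{\kappa\tau}v$. An equation $\partial_\tau h+\kappa\operatorname{div}(vh)=H$ will always mean that $U_{-\tau}h_\tau$ is $C^1$ in $\mathcal M_K$, with derivative $U_{-\tau}H_\tau$. For normalised solutions this holds in every $\mathcal M_q$.

For $\gamma=0$ we have $D=1$, and (6) is solved by Wild's sum
$$S_\tau g=U_\tau\sum_{j\ge1}e^{-\tau}(1-e^{-\tau})^{j-1}g^{(j)},\qquad g^{(1)}=g,\quad g^{(j)}=\frac1{j-1}\sum_{i=1}^{j-1}Q_0^+(g^{(i)},g^{(j-i)}).\tag{7}$$

**Lemma 4.** *For a large structural $M$, let $\mathcal K$ be the set of centred probability measures with $m_2=1$ and $m_K\le M$. Then $S_\tau\mathcal K\subset\mathcal K$. For small $\gamma>0$, every normalised solution lies in $\mathcal K$ for all large $\tau$.*

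*Proof.* We have $m_1\le1$ and $m_{K+\gamma-1}\le1$. For small $\gamma\ge0$, Lemma 2, (4) and Lemma 1 give
$$\frac{dm_K}{d\tau}\le\big[K\kappa-4^{-\gamma}(1-\Lambda(K))\big]m_K+C\le-\frac\mu2m_K+C.\qquad∎$$

## 3. Contraction in a weak norm

Let $\hat h(\xi)=\int e^{-i\xi\cdot v}\,dh$, and define $\xi^\pm$ in the same way as $u^\pm$. Applying to $n$ the reflection that exchanges the directions of $u$ and $\xi$ gives Bobylev's identity
$$2\,\widehat{Q_0^+(f,g)}(\xi)=\mathbb E_\xi\big[\hat f(\xi^+)\hat g(\xi^-)+\hat f(\xi^-)\hat g(\xi^+)\big].\tag{8}$$

For a symmetric matrix $\Sigma$, let $\Gamma_\Sigma$ be the Schwartz function with Fourier transform $-\frac12(\xi\cdot\Sigma\xi)e^{-|\xi|^2}$. For $h\in\mathcal M_s$ with zero mass and momentum, define
$$\Sigma_h=\int v\otimes v\,dh,\qquad h^\circ=h-\Gamma_{\Sigma_h},\qquad|h^\circ|_s=\sup_{\xi\neq0}\frac{|\widehat{h^\circ}(\xi)|}{|\xi|^s},\qquad N(h)=|\Sigma_h|+|h^\circ|_s .$$
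The moments of $h^\circ$ vanish up to order two. By Taylor's formula and the definition of $N$,
$$N(h)\le C\|h\|_s,\qquad|\hat h(\xi)|\le CN(h)\langle\xi\rangle^s .\tag{9}$$

**Lemma 5.** *Let $p_\tau\in\mathcal K$, and let $h_\tau$ have zero mass, momentum and energy. If $\partial_\tau h+\kappa\operatorname{div}(vh)=2Q_0(p,h)+\mathcal E$, then*
$$N(h_\tau)\le Ce^{-\mu\tau}N(h_0)+C\int_0^\tau e^{-\mu(\tau-\sigma)}N(\mathcal E_\sigma)\,d\sigma .$$

*Proof.* The matrix $\Sigma=\Sigma_h$ is traceless and equals $\iint u\otimes u\,dp\,dh$. By (2),
$$\Sigma'=-\lambda\Sigma+\Sigma_{\mathcal E}.$$
It follows that
$$\partial_\tau h^\circ+\kappa\operatorname{div}(vh^\circ)+h^\circ=2Q_0^+(p,h^\circ)+\mathcal E^\circ+\rho,$$
where $\rho=2Q_0(p,\Gamma_\Sigma)-\kappa\operatorname{div}(v\Gamma_\Sigma)+\lambda\Gamma_\Sigma$. By (2) again, the moments of $\rho$ vanish up to order two. Hence $|\rho|_s\le C\|\rho\|_s\le C|\Sigma|$.

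By (8), $|2Q_0^+(p,h^\circ)|_s\le\Lambda(s)|h^\circ|_s$. The map $U_\tau$ multiplies $|\cdot|_s$ by $e^{s\kappa\tau}$. Duhamel's formula and Gronwall's lemma therefore give
$$|h_\tau^\circ|_s\le e^{-\Delta(s)\tau}|h_0^\circ|_s+\int_0^\tau e^{-\Delta(s)(\tau-\sigma)}\big(|\mathcal E_\sigma^\circ|_s+C|\Sigma_{h_\sigma}|\big)\,d\sigma .$$
Insert the solution of the ODE for $\Sigma$, and use $\Delta(s)\ge\mu$ and $\lambda\ge2\mu$. ∎

For $0<\gamma\le1/8$ we have $|x^\gamma-1|\le\gamma|\log x|\max(1,x^{1/8})$. Hence
$$|u|^2\big||u|^\gamma-1\big|\le C\gamma\langle u\rangle^{9/4},\qquad\big||u|^\gamma-1\big|\le\mathbf 1_{|u|<\gamma}+C\gamma|\log\gamma|\,\langle u\rangle^{1/4}.\tag{10}$$
Since $D(g)-1=\frac12\iint|u|^2(|u|^\gamma-1)\,dg\,dg$, we obtain, for $g,\tilde g\in\mathcal K$,
$$|D(g)-1|\le C\gamma,\qquad|D(g)-D(\tilde g)|\le C\gamma\|g-\tilde g\|_k .\tag{11}$$

**Lemma 6.** *Let $g$ be a normalised solution that lies in $\mathcal K$ for all $\tau\ge0$.*

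*(a) For $\bar g\in\mathcal K$, we have $N(g_\tau-S_\tau\bar g)\le Ce^{-\mu\tau}N(g_0-\bar g)+C\gamma$.*

*(b) If $\tilde g$ is another such solution and $h=g-\tilde g$, then*
$$N(h_\tau)\le Ce^{-\mu\tau}\|h_0\|_k+C\gamma\int_0^\tau e^{-\mu(\tau-\sigma)}\|h_\sigma\|_k\,d\sigma .$$

*Proof.* The measure $\pi=Q_0(\delta_v,\delta_{v_*})$ has zero mass and momentum and total variation at most $2$. It is supported within distance $|u|$ of $v_*$. So $|\Sigma_\pi|\le C|u|^2$ and
$$\hat\pi(\xi)=e^{-i\xi\cdot v_*}\big(-\tfrac12\xi\cdot\Sigma_\pi\xi+O(|u|^s|\xi|^s)\big).$$
Since $|e^{-i\xi\cdot v_*}-e^{-|\xi|^2}|\le C\langle v_*\rangle^{1/4}|\xi|^{1/4}$, we get $N(\pi)\le C|u|^2\langle v\rangle^{1/4}\langle v_*\rangle^{1/4}$. Integrating and using (10), we find for all $f_1,f_2\in\mathcal M_k$ that
$$N(Q_0(f_1,f_2))\le C\|f_1\|_k\|f_2\|_k,\qquad N\big((Q_\gamma-Q_0)(f_1,f_2)\big)\le C\gamma\|f_1\|_k\|f_2\|_k .\tag{12}$$

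For (a), apply Lemma 5 with $p=\frac12(g_\tau+S_\tau\bar g)$ and $\mathcal E=Q_\gamma(g,g)/D(g)-Q_0(g,g)$. By (11) and (12), $N(\mathcal E)\le C\gamma$.

For (b), put $p=\frac12(g+\tilde g)$. Then
$$\partial_\tau h+\kappa\operatorname{div}(vh)=\frac{2Q_\gamma(p,h)}{D(g)}+\Big(\frac1{D(g)}-\frac1{D(\tilde g)}\Big)Q_\gamma(\tilde g,\tilde g).\tag{13}$$
By (11) and (12), the right side is $2Q_0(p,h)+\mathcal E$ with $N(\mathcal E)\le C\gamma\|h\|_k$. Apply Lemma 5. ∎

Estimate (b) is not closed, because its right side contains the strong norm. The next two sections close it.

## 4. Every solution becomes almost smooth

Put $[F]=\sup_\xi\langle\xi\rangle^{d+3}|\hat F(\xi)|$, so that $\|F\|_{L^\infty}\le C[F]$. Call $g$ **$(\delta,L)$-regular** if some finite signed measure $F$ satisfies
$$\|g-F\|_0\le\delta,\qquad[F]\le L .$$
This is a convex condition on $g$.

**Proposition 7.** *For every $\delta\in(0,\frac12]$ there are $L,\gamma_1>0$, depending only on $\delta$ and the structural data, with the following property. For $0<\gamma\le\gamma_1$, every normalised solution is $(\delta,L)$-regular for all large $\tau$.*

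The point is that $L$ and $\gamma_1$ do not depend on the solution.

We use a truncated gain operator $Q^\eta$. For $d\ge2$, it is $Q_0^+$ with $a$ replaced by $a\mathbf 1_{[\eta,1-\eta]}$. This removes a fraction at most $\vartheta(\eta)$ of the collisions, where $\vartheta$ is structural and $\vartheta(\eta)\to0$ as $\eta\to0$. For $d=1$, put $Q^\eta=Q_0^+$ and $\vartheta=0$, and take $\eta\le1-\beta$. In both cases (8) holds for $Q^\eta$ with the truncated kernel, on whose support
$$\tfrac\eta2|\xi|\le|\xi^\pm|\le|\xi| .\tag{14}$$
In particular, $[Q^\eta(F,g)]\le C_\eta[F]\,\|g\|_0$.

### 4.1 Smoothing by the Maxwell flow for $d\ge2$

**Lemma 8.** *Let $d\ge2$ and $\delta>0$. There are $T$ and $L$, depending only on $d,A,\delta$, such that $S_Tg$ is $(\delta,L)$-regular for every $g\in\mathcal K$.*

*Proof.* We first show that
$$\Big|\int e^{i(x\cdot n)(y\cdot n)}\,dn\Big|\le C(|x||y|)^{-1/2}.\tag{15}$$
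Project $n$ onto a plane containing $x$ and $y$, and let $(\varrho,\phi)$ be polar coordinates of the projection. The phase equals $\frac12|x||y|\varrho^2(\cos\phi_0+\cos(2\phi-\phi_0))$, where $\phi_0$ is the angle between $x$ and $y$. The average over $\phi$ has modulus $|J_0(\frac12|x||y|\varrho^2)|\le C(|x||y|)^{-1/2}\varrho^{-1}$, where $J_0$ is the Bessel function. Since $\int\varrho^{-1}dn<\infty$, (15) follows.

*Step 1: a smooth piece of positive mass.* We have $\iint|u|^2dg\,dg=2$ and $\iint|u|^Kdg\,dg\le C$. Hölder's inequality gives $(g\otimes g)(|u|\ge1)\ge c$. Let $F_1$ be the part of $Q_0^+(g,g)$ produced by pairs with $|u|\ge1$. Its mass is at least $c$.

We have $F_1\le A\tilde F$, where $\tilde F$ is defined in the same way with $a$ replaced by $1$. By (15), the Fourier transform of $\tilde F$ is bounded by $C\langle\xi\rangle^{-1/2}$. The Fourier formula for Riesz energies gives
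$$\iint|u|^{-1/2}dF_1\,dF_1\le A^2\iint|u|^{-1/2}d\tilde F\,d\tilde F\le C\int|\xi|^{1/2-d}\langle\xi\rangle^{-1}d\xi\le C .$$
Expanding the square and using (15) again,
$$\int|\hat F_1(\xi^\pm)|^2\,dn\le C|\xi|^{-1/2}\iint|u|^{-1/2}dF_1\,dF_1\le C|\xi|^{-1/2}.$$

Fix $\eta$ with $\vartheta(\eta)\le\frac12$, and set $F_{j+1}=Q^\eta(F_j,F_j)$. By (8) and Cauchy–Schwarz, $|\hat F_2(\xi)|\le C\langle\xi\rangle^{-1/2}$. By (14), each further step doubles the decay exponent. At each step, the new mass is at least half the square of the old one. So for some $j=j(d)$, the measure $F_j$ has mass at least $c$ and $[F_j]\le C$.

By induction, $F_j\le C_j\,g^{(2^j)}$. Hence (7) gives a decomposition
$$p:=S_1g=F+P,\qquad F,P\ge0,\quad[F]\le C,\quad\|P\|_0\le1-c_0,$$
with $c_0>0$ structural.

*Step 2: the smooth piece takes over.* Now let $\eta>0$ be arbitrary. We claim that the Wild terms of $p$ split as $p^{(j)}=H_j+P_j$, with
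$$H_j,P_j\ge0,\qquad[H_j]\le C_{j,\eta},\qquad\|P_j\|_0\le(1-c_0)^j+(j-1)\vartheta(\eta).$$
This holds for $j=1$. For the induction step, note that
$$Q_0^+(p^{(i)},p^{(j-i)})\ge Q^\eta(H_i,p^{(j-i)})+Q^\eta(P_i,H_{j-i}).$$
The right side has $[\,\cdot\,]\le C_{j,\eta}$. The difference of the two sides has mass at most $\|P_i\|_0\|P_{j-i}\|_0+\vartheta(\eta)$. Since all masses are at most $1$, the claim follows.

Finally, $\sum_je^{-\tau}(1-e^{-\tau})^{j-1}(1-c_0)^j\le e^{-\tau}/c_0$. Choose $\tau$ so that this is at most $\delta/3$. Next discard a tail of the sum (7) of mass at most $\delta/3$. Then choose $\eta$ so that $(j-1)\vartheta(\eta)\le\delta/3$ in the remaining terms. This proves the lemma with $T=\tau+1$. ∎

### 4.2 Non-concentration

When $d=1$, let $G_0(v)=\frac2\pi(1+v^2)^{-2}$ be the explicit Maxwell profile [16]. Its transform $\hat G_0(\xi)=(1+|\xi|)e^{-|\xi|}$ satisfies
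$$\kappa\xi\hat G_0'(\xi)+\hat G_0(\beta\xi)\hat G_0((1-\beta)\xi)=\hat G_0(\xi),$$
so $S_\tau G_0=G_0$. We take $M$ large enough that $G_0\in\mathcal K$. Lemmas 4 and 6(a) then give
$$N(g_\tau-G_0)\le C\gamma\quad\text{for large }\tau\qquad(d=1).\tag{16}$$

**Lemma 9.** *Let $d\ge1$ and let $\gamma$ be small. Every normalised solution satisfies, for all large $\tau$, all $v$ and all $T\ge0$,*
$$\nu_{g_\tau}(v)\ge1-\varepsilon(\gamma),\qquad\int\big||v-v_*|^\gamma-1\big|\langle v_*\rangle^k\,g_\tau(dv_*)\le\varepsilon(\gamma)\langle v\rangle,\tag{17}$$
$$\|g_{\tau+T}-S_Tg_\tau\|_0\le e^T\varepsilon(\gamma).\tag{18}$$

*Proof.* Fix $\delta>0$. For large $\tau$ there is a $(\delta,L_\delta)$-regular measure $\bar g$ with $N(g_\tau-\bar g)\le C\gamma$. If $d\ge2$, take $\bar g=S_Tg_{\tau-T}$ and use Lemmas 8 and 6(a). If $d=1$, take $\bar g=G_0$.

Let $\psi$ be smooth, with $\mathbf 1_{B(0,1)}\le\psi\le\mathbf 1_{B(0,2)}$. Test against $\psi((\cdot-v)/\gamma^{1/3})$ and use (9). This gives
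$$g_\tau(B(v,\gamma))\le\delta+CL_\delta\gamma^{d/3}+C\gamma^{1-s/3}.$$
Choosing $\delta=\delta(\gamma)\to0$ slowly enough, we get $\sup_vg_\tau(B(v,\gamma))\le\varepsilon(\gamma)$ for large $\tau$.

The first bound in (17) follows from $\nu_{g_\tau}(v)\ge\gamma^\gamma(1-g_\tau(B(v,\gamma)))$. The second follows from (10), Hölder's inequality and $K=k+\frac14$.

By (11) and (17), $\mathcal E=Q_\gamma(g,g)/D(g)-Q_0(g,g)$ satisfies $\|\mathcal E\|_0\le\varepsilon(\gamma)$ at all large times. Let $y(T)$ be the left side of (18). Duhamel's formula gives
$$y(T)\le\int_0^Te^{-(T-\sigma)}\big(2y(\sigma)+\varepsilon(\gamma)\big)\,d\sigma,$$
and Gronwall's lemma gives (18). ∎

**Proof of Proposition 7 for $d\ge2$.** Apply Lemma 8 with $\delta/2$. Then take $\gamma$ so small that $e^T\varepsilon(\gamma)\le\delta/2$ in (18). ∎

### 4.3 Proof of Proposition 7 for $d=1$

In dimension one, collisions do not smooth singular measures. We use instead the fact that repeated collisions mix many different scales.

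Start with one weight equal to $1$, and let each weight $w$ split at rate $1$ into $\beta w$ and $(1-\beta)w$. Let $w_1\ge\dots\ge w_Z$ be the weights at time $T$. Then (7) reads
$$\widehat{S_Tg}(\xi)=\mathbb E\prod_{i=1}^Z\hat g(w_ie^{\kappa T}\xi).\tag{19}$$
The number $Z$ is geometric with mean $e^T$. Also $\sum w_i=1$ and $\mathbb E\sum w_i^q=e^{(\Lambda(q)-1)T}$.

*Step 1: the weights are spread out.* Put $\ell=e^{-1.1T}$ and $J=\lfloor\frac12e^{\kappa T/2}\rfloor$. Each of the following events has probability tending to $1$ as $T\to\infty$.

* *At least $J$ weights are $\ge2\ell$.* Since $\mathbb E\sum w_i^2=e^{-2\kappa T}$, we have $w_1\le e^{-\kappa T/2}$ with high probability. The weights below $2\ell$ add up to at most $2\ell Z$, which is at most $\frac12$ with high probability.
* *At least three weights are $\le\ell$.* Since $\Lambda(\frac12)\le\sqrt2$, the expected number of weights above $\ell$ is at most $\ell^{-1/2}e^{(\sqrt2-1)T}\le e^{0.97T}$. On the other hand, $e^{-T}Z$ converges in law to an exponential variable.
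* *All weights are $\ge\ell_0$,* for a sufficiently small $\ell_0=\ell_0(T)>0$.

Let $\Omega$ be the intersection of these events. Fix $T$ so large that
$$\mathbb P(\Omega^c)\le\delta/4,\qquad2\ell\le1,\qquad J\ge3,\qquad2^{3-J}(2\ell)^{-4}\le\tfrac12 .$$
Define the set of bad frequencies
$$B_\tau=\{\xi\ge3:|\hat g_\tau(\xi)|>\tfrac12\}.$$
We have $\hat G_0<\frac14$ on $[3,\infty)$. By (9), (16) and (18), we can choose $\gamma_1$ so that, for $\gamma\le\gamma_1$ and large $\tau$,
$$B_\tau\subset(3/\ell_0,\infty),\qquad\|g_{\tau+T}-S_Tg_\tau\|_0\le\delta/4 .$$

*Step 2: the bad frequencies disappear.* Suppose that $B_\tau\subset[x,y]$ with $x>0$, and that $\xi\in B_{\tau+T}$. Put $\xi'=e^{\kappa T}\xi$. On $\Omega$, every $w_i\xi'$ is at least $3$.

If $\ell\xi'<x$ or $2\ell\xi'>y$, then on $\Omega$ at least three of the points $w_i\xi'$ lie outside $B_\tau$. By (19), $|\hat g_{\tau+T}(\xi)|\le\frac18+\frac\delta2<\frac12$, a contradiction. Therefore
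$$B_{\tau+T}\subset e^{-\kappa T}\Big[\frac x\ell,\frac y{2\ell}\Big].$$
The ratio of the endpoints has been halved, and the set is empty once this ratio is below $1$. The same argument shows that $B_{\tau+T}$ is empty if $B_\tau$ is.

The map $\tau\mapsto g_\tau$ is continuous into $L^1$. By the Riemann–Lebesgue lemma, the sets $B_\tau$ are uniformly bounded when $\tau$ ranges over a compact interval of length $T$. Iterating from such an interval, we find that $B_\tau$ is empty for all large $\tau$.

*Step 3: the regularity improves.* Let $\tau$ be large, and suppose that $g_\tau=F+P$ with $\|P\|_0\le\delta$ and $[F]\le L'$. With $\xi'=e^{\kappa T}\xi$, define a signed measure $F'$ by
$$\hat F'(\xi)=\mathbb E\Big[\mathbf 1_\Omega\big(\hat F(w_1\xi')\hat g_\tau(w_2\xi')+\hat P(w_1\xi')\hat F(w_2\xi')\big)\prod_{i\ge3}\hat g_\tau(w_i\xi')\Big].$$
Compared with (19), we have omitted the event $\Omega^c$ and the term with two factors $P$. Hence
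$$\|g_{\tau+T}-F'\|_0\le\tfrac\delta4+\tfrac\delta4+\delta^2\le\delta,$$
and in particular $|\hat F'|\le2$.

If $|\xi|\ge3/(2\ell)$, the factors with $3\le i\le J$ have modulus at most $\frac12$, by Step 2. For such $\xi$,
$$\langle\xi\rangle^4|\hat F'(\xi)|\le2L'(2\ell)^{-4}\,2^{2-J}\le L'/2 .$$
So $g_{\tau+T}$ is $(\delta,\max(L'/2,L))$-regular, where $L=2\langle3/(2\ell)\rangle^4$.

Schwartz functions are dense in $L^1$, so a single finite $L'$ works for all $\tau$ in a compact interval of length $T$. After finitely many iterations, $g_\tau$ is $(\delta,L)$-regular for all later $\tau$. ∎

## 5. The estimate in the strong norm

**Proposition 10.** *For small $\gamma$, the difference $h=g-\tilde g$ of two normalised solutions satisfies*
$$\frac d{d\tau}\|h_\tau\|_k\le-\frac\mu2\|h_\tau\|_k+CN(h_\tau)\qquad\text{for a.e. }\tau\ge\tau_0 .$$
*Here $\tau_0$ is any time after which both solutions lie in $\mathcal K$, satisfy (17), and are $(\delta,L)$-regular. The number $\delta$ is structural and is fixed in the proof, and $L$ is given by Proposition 7.*

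*Proof.* The average $p=\frac12(g+\tilde g)$ has the same three properties. In (13), write
$$2Q_\gamma(p,h)=2Q_\gamma^+(p,h)-\nu_ph-\nu_hp.$$
Since $h$ has zero mass, $\nu_h(v)=\int(|u|^\gamma-1)\,h(dv_*)$. So $\|\nu_hp\|_k\le\varepsilon(\gamma)\|h\|_k$ by (17). By (11), the last term in (13) has norm at most $C\gamma\|h\|_k$.

Differentiating $\|h_\tau\|_k=\int\langle e^{\kappa\tau}v\rangle^k\,d|U_{-\tau}h_\tau|$ gives
$$\frac d{d\tau}\|h\|_k\le(k\kappa+\varepsilon(\gamma))\|h\|_k+\frac1{D(g)}\Big(2\|Q_\gamma^+(p,h)\|_k-\int\nu_p\langle v\rangle^k\,d|h|\Big).\tag{20}$$

*Large velocities.* By (3), $\langle v'\rangle\le r_+\langle v\rangle+2\langle v_*\rangle$ and $\langle v_*'\rangle\le r_-\langle v\rangle+2\langle v_*\rangle$. Using $(x+y)^k\le x^k+C(x^{k-1}y+y^k)$ and $p\in\mathcal K$, we get
$$2\|Q_\gamma^+(p,\delta_v)\|_k\le\Lambda(k)\nu_p(v)\langle v\rangle^k+C\langle v\rangle^{k-1/2}.$$
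Fix a structural $R_1$ such that the last term is at most $\frac\mu8\langle v\rangle^k$ for $|v|\ge R_1$. Let $\chi=\psi(\cdot/R_1)$, with $\psi$ as in the proof of Lemma 9.

Apply the preceding bound to $(1-\chi)h$. For $\chi h$, (17) gives $\|(Q_\gamma^+-Q_0^+)(p,\chi h)\|_k\le\varepsilon(\gamma)\|h\|_k$. By (11), (17) and Lemma 1,
$$k\kappa-(1-\Lambda(k))\frac{\nu_p(v)}{D(g)}\le-\mu+\varepsilon(\gamma).$$
Thus (20) becomes
$$\frac d{d\tau}\|h\|_k\le\Big(-\frac{7\mu}8+\varepsilon(\gamma)\Big)\|h\|_k+2\|X\|_k,\qquad X=Q_0^+(p,\chi h).\tag{21}$$

*Bounded velocities.* We have $\|X\|_K\le C\|h\|_0$. Choose $F$ with $\|p-F\|_0\le\delta$ and $[F]\le L$, and put $Y=Q^\eta(F,\chi h)$. Then
$$\|X-Y\|_0\le(\vartheta(\eta)+\delta)\|h\|_0 .$$
Since $\hat\chi$ is a Schwartz function, (9) gives $|\widehat{\chi h}(\xi)|\le CN(h)\langle\xi\rangle^s$. By (8) and (14),
$$|\hat Y(\xi)|\le C_\eta L\,N(h)\,\langle\xi\rangle^{s-d-3}.$$
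This is integrable, so $\|Y\|_{L^\infty}\le C_\eta L\,N(h)$. Splitting the integral at $|v|=R_2$, we obtain
$$\|X\|_k\le\big(CR_2^{-1/4}+\langle R_2\rangle^k(\vartheta(\eta)+\delta)\big)\|h\|_0+C_\eta L\langle R_2\rangle^{k+d}N(h).$$

Choose $R_2$, and then $\eta$ and $\delta$, so that the coefficient of $\|h\|_0$ is at most $\mu/16$. These choices are structural, and so are the resulting $L$ and $\gamma_1$ in Proposition 7. Finally take $\gamma\le\gamma_1$ so small that $\varepsilon(\gamma)\le\mu/4$ in (21). ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Solutions exist by Lemma 3.

*Contraction.* Let $g,\tilde g$ be normalised solutions and let $h=g-\tilde g$. Translate time so that $\tau_0=0$ in Proposition 10. Put $W(\tau)=\sup_{\sigma\le\tau}e^{\mu\sigma/4}\|h_\sigma\|_k$. Lemma 6(b) gives
$$e^{\mu\tau/4}N(h_\tau)\le C\|h_0\|_k+C\gamma W(\tau).$$
Integrating Proposition 10 then gives $W(\tau)\le C\|h_0\|_k+C\gamma W(\tau)$. Choose $\gamma_0\le\mu/2$ below all the previous thresholds, and so small that $C\gamma_0\le\frac12$ here. Undoing the translation, we obtain
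$$\|g_\tau-\tilde g_\tau\|_k\le Ce^{-\mu(\tau-\tau_0)/4}\|g_{\tau_0}-\tilde g_{\tau_0}\|_k\le Ce^{-\mu(\tau-\tau_0)/4}\qquad(\tau\ge\tau_0).\tag{22}$$

*Existence and uniqueness of the profile.* Apply (22) with $\tilde g_\tau=g_{\tau+\sigma}$. The same $\tau_0$ works for every $\sigma\ge0$. So $g_\tau$ is Cauchy in $\mathcal M_k$, and its limit $G\in\mathcal K$ satisfies
$$\|g_\tau-G\|_k\le Ce^{-\mu(\tau-\tau_0)/4}.\tag{23}$$
By (22), all normalised solutions have the same limit.

Passing to the limit in (6) gives $\kappa D(G)\operatorname{div}(vG)=Q_\gamma(G,G)$ in the sense of distributions. Put $\zeta=\gamma\kappa D(G)$. The image of $G$ under $v\mapsto(1+\zeta t)^{-1/\gamma}v$ is then a solution of (1). So $G$ is a profile, and it has moments of all orders by Lemma 3. Any profile (absolutely continuous if $d=1$) is a constant normalised solution, and hence equals $G$. By uniqueness, $G$ is radial.

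*Absolute continuity.* If $d=1$, then $G$ is a total variation limit of densities. Let $d\ge2$. Since $\operatorname{div}(vG)$ is a finite measure, the law of $|v|$ under $G$ has a density on $(0,\infty)$. As $G$ is radial, it only remains to exclude an atom at $0$.

Test the stationary equation against $\psi(v/r)$ and let $r\to0$. The drift term tends to zero, so
$$\nu_G(0)\,G(\{0\})=Q_\gamma^+(G,G)(\{0\}).$$
The right side vanishes, because $u^\pm$ have atomless laws when $u\ne0$. Since $\nu_G(0)>0$, we get $G(\{0\})=0$. This proves part 1.

*Rates.* By (5), $E(t)=O(t^{-2/\gamma})$. Hence
$$e^{-\mu\tau/4}=\big(E(t)/E(1)\big)^{\mu/(8\kappa)}=O\big(t^{-\mu/(4\kappa\gamma)}\big).$$
Since $4\kappa\le1-\alpha^2$, (23) proves part 2. By (5) and (11), $\frac d{dt}E^{-\gamma/2}=\zeta+O(t^{-b})$. Integrating, with $b\ge2$, proves part 3. ∎

### Proof of Theorem B

We use two published facts about hard spheres in $\mathbb R^3$.

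* Absolutely continuous solutions in our class are determined by their initial value [7].
* For every $M_0$ there is $\alpha_{**}<1$ with the following property [9, Theorem 1.1(i),(iv)]. Let $\alpha\in(\alpha_{**},1)$, and let $f_0$ be a centred probability density with $m_2(f_0)=1$ and $m_3(f_0)\le M_0$. Then the solution, written in self-similar variables, converges in $\|\cdot\|_2$ to the unique self-similar profile. Since dilations act continuously on $L^1\cap\mathcal M_2$, this gives $\|f_t^\natural-G\|_2\to0$.

Equation (1) is invariant under time translation, and under dilation of velocities combined with a linear change of time. By Lemma 3, it therefore suffices to find an absolute $M_0$ such that, for $\alpha$ near $1$, every normalised solution reaches the set $\{m_3\le M_0\}$.

Take $\gamma=1$ and $q=3$ in Lemma 2. With (4) and $1-\Lambda(3)\ge\mu$, this gives
$$D(g)\frac{dm_3}{d\tau}\le\Big(6\kappa-\frac\mu2\Big)m_4+Cm_3 .$$
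Here $\mu$ and $C$ are absolute constants. If $\alpha$ is close enough to $1$, then $6\kappa\le\mu/4$. Since $m_4\ge m_3^2$, the right side is at most $m_3(C-\mu m_3/4)$. Since $D(g)\le2m_3$, we get $dm_3/d\tau\le-1$ whenever $m_3\ge M_0:=4(C+2)/\mu$. So $m_3\le M_0$ after a finite time. ∎
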